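\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bn}{\mathbb N}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bq}{\mathbb Q}
\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spn}{span}

\title{Spectral Self-Similar Measures and Hadamard Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be the invariant measure of the maps $\sigma_bx=R^{-1}(x+b)$,
$b\in B$, where the real expansion $R$, the real digits $B\ni0$ and the
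probability weights are arbitrary. On the line we determine exactly when
$L^2(\mu)$ has an orthonormal basis of exponentials. The weights must be equal,
$R$ must be an integer, and $B$ must be a multiple of a set of integers, as
\L aba and Wang conjectured. The one remaining condition is the existence of a
finite object, a \emph{complete Hadamard graph}, which replaces the Hadamard
matrix and the Cuntz relations of Jorgensen and Pedersen by Cuntz--Krieger
relations. This condition can be decided by an algorithm. We use it to disprove
the modified \L aba--Wang conjecture of An, He and Lai. In $\br^d$ we show that
a basis of exponentials forces $R$ to have an algebraic eigenvalue, and forces
a scalar $R$ to be rational.
\end{abstract}

\maketitle

\section{Introduction}

A probability measure $\mu$ on $\br^d$ is \emph{spectral}, with
\emph{spectrum} $\Lam$, if the functions $e_\lam(x)=e^{2\pi i\lam\cdot x}$,
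$\lam\in\Lam$, form an orthonormal basis of $L^2(\mu)$. For the invariant
measure of an affine system $\sigma_bx=R^{-1}(x+b)$, $b\in B$, Jorgensen and
Pedersen \cite{JP1} connected the orthogonality of exponentials with Hadamard
matrices. Their Theorem 6.1 starts from an invariant lattice and a set $L$
which forms a Hadamard matrix with $B$, and obtains the Cuntz relations for the
operators $T_\ell e_t=e_{R^*t+\ell}$. Their Theorem 5.2 is a partial converse.
It presupposes the lattice and the set $L$, together with conditions of
totality, maximality and orthogonality. Such Hadamard systems are now known to
give spectral measures: the first singular example is in \cite{JP2}, the
theorem on the line in \cite{LW}, and the general theorem in \cite{DHL}. The
subject of this paper is the converse, with nothing presupposed.

The converse has an arithmetic part. For a spectral $\mu$ on the line with
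$0\in B$, \L aba and Wang \cite{LW} conjectured that (a) the weights are equal,
(b) $R$ is an integer, and (c) $B$ is a multiple of a set of integers. Deng and
Chen \cite{DC} proved (a). Statement (b) was proved for two digits by Dai
\cite{Da}, for consecutive digits by Dai, He and Lau \cite{DaHL}, and for masks
whose zeros lie in a lattice by An and Wang \cite{AW}. Very recently Lu
\cite{Lu} proved (b) under the assumption that the digits are integers. The
absolutely continuous case \cite{DL} and the case of at most four digits
\cite{AHL} are also settled. We prove (b) and (c) for all real digit sets
(Theorems \ref{rational} and \ref{necessary}).

The other part of the converse is to find the condition on an integral pair
$(R,B)$ which is equivalent to spectrality. Consider three candidates:
\begin{enumerate}
\item[(i)] $(R,B)$ belongs to a \emph{Hadamard triple} $(R,B,L)$;
\item[(ii)] after rescaling and iteration, $(R,B)$ belongs to a
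\emph{product-form Hadamard triple} in the sense of An and Lai \cite{AL};
\item[(iii)] $(R,B)$ has a \emph{complete Hadamard graph}, that is, the
operators $T_\ell$ satisfy Cuntz--Krieger relations on finitely many subspaces,
each determined by finitely many digits, and modulations of these subspaces
decompose $L^2(\mu)$ (see Section 3).
\end{enumerate}
Condition (i) is not necessary, by an example of Dutkay and Jorgensen
\cite{DJ}. The same example refutes a further clause of the conjecture in
\cite{LW}, that the digits tile $\bz/R\bz$. Condition (ii) is sufficient
\cite{AL}, and its necessity is the \emph{modified \L aba--Wang conjecture} of
\cite{AHL}. We disprove it in Theorem \ref{counter}. Our main result, Theorem
\ref{main}, says that (iii) is necessary and sufficient, and that it is
decidable. This classifies the spectral self-similar measures on the line with
a common contraction ratio.

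The difficulty with real digits is that the zeros of the mask are not periodic,
so the arguments for integer digits have no arithmetic to start from. Section 4
obtains the arithmetic from completeness. It does so in every dimension.
Sections 5--7 concern the line only.

\section{Basic Assumptions}

Throughout, $R$ is a real $d\times d$ matrix whose eigenvalues have modulus
greater than one, $R^*$ is its transpose, and $B\subset\br^d$ has $N\ge2$
elements. Translating $B$ only translates the measure, so we assume $0\in B$.
Given weights $p_b>0$ with sum one, $\mu$ is the probability measure with
$\mu=\sum_bp_b\,\mu\circ\sigma_b^{-1}$, see \cite{Hu}. It is the law of
\begin{equation}\label{coding}
x=\sum_{j\ge1}R^{-j}b_j,
\end{equation}
where the digits $b_j$ are independent with law $(p_b)$. Spectra are always
translated so as to contain $0$.

The first lemma is known, see \cite{DC} and also \cite{DL}. We include a proof
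of the form we need.

\begin{lemma}\label{uniform}
If $\mu$ is spectral, then $p_b=1/N$ for all $b$, and the point \eqref{coding}
almost surely determines its digits.
\end{lemma}

\begin{proof}
For a word $w\in B^k$ let $\sigma_w$ be the corresponding composition, and let
$h_w$ be the density of $\mu\circ\sigma_w^{-1}$ with respect to $\mu$. It is
bounded. For bounded $f$, the measures $(f\mu)\circ\sigma_w^{-1}$, $w\in B^k$,
are translates of one another. By Parseval's identity their densities have the
same squared norm $\int|f|^2(h_w\circ\sigma_w)\,d\mu$. Hence
$g_k=h_w\circ\sigma_w$ depends only on $k$, and it is positive almost
everywhere. The chain rule gives $g_{k+1}=g_k\cdot(g_1\circ\sigma_w)$ for
$w\in B^k$. So $g_1(x)$ does not depend on the first $k$ digits, for any $k$,
and by the zero--one law it is a constant $c$. Thus $h_b=c1_{A_b}$ for some
sets $A_b$, and $\sum_bcp_b1_{A_b}=1$ almost everywhere.

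If $cp_b=1$, then $A_b$ is disjoint from the other sets up to measure zero.
Order $B$ by a linear functional which is injective on $R^{-1}B$. Near the
minimum of the functional on the support of $\mu\circ\sigma_b^{-1}$, the set
$A_b$ has a part of positive measure which misses all later sets. Induction
along the order gives $cp_b=1$ for every $b$. So the weights are equal and the
$A_b$ are disjoint. Hence $x$ determines its first digit, and then all digits.
\end{proof}

From now on the weights are equal. Let $\cH=L^2(B^\bn)$, with the uniform
product measure. Through \eqref{coding}, $L^2(\mu)$ is a subspace of $\cH$
containing every $e_\lam$. By Lemma \ref{uniform}, $\Lam$ is a spectrum if and
only if $\{e_\lam\}_{\lam\in\Lam}$ is an orthonormal basis of $\cH$.

For $I\subset\bn=\{1,2,\dots\}$ let $\cH_I$ be the space of functions of the
digits $b_j$, $j\in I$. Thus $\cH=\cH_I\otimes\cH_{I^c}$. Intervals such as
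$[1,k]$ or $(k,\infty)$, when used as index sets, consist of integers. Put
\[
e(t)=e^{2\pi it},\qquad e_\lam^I=\prod_{j\in I}e(\lam\cdot R^{-j}b_j),\qquad
m(\xi)=\frac1N\sum_{b\in B}e(\xi\cdot b).
\]
Then $\hat\mu(\xi):=\int e_\xi\,d\mu=\prod_{j\ge1}m(R^{*-j}\xi)$, and
\[
\ip{e_\lam^I}{e_\kappa^I}=\prod_{j\in I}m\bigl(R^{*-j}(\lam-\kappa)\bigr).
\]
These products converge absolutely, so they vanish only if a factor does. We
say that \emph{level $j$ separates} $\lam$ and $\kappa$ if the $j$th factor is
zero.

Let $\Lam$ be a spectrum and $I$ a finite set. Parseval's identity for $gh$,
summed over $g$ in an orthonormal basis of $\cH_I$, gives
\begin{equation}\label{frame}
\sum_{\lam\in\Lam}|\ip{h}{e_\lam^{I^c}}|^2=N^{|I|}\|h\|^2,
\qquad h\in\cH_{I^c}.
\end{equation}
In particular,
\begin{equation}\label{mass}
\sum_{\lam\in\Lam\setminus\{0\}}w_k(\lam)=N-1,\qquad\text{where}\quad
w_k(\lam)=\prod_{j\ne k}|m(R^{*-j}\lam)|^2 .
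\end{equation}

We also need an elementary fact about tensors.

\begin{lemma}\label{tensor}
Suppose that $u_1\otimes\dots\otimes u_J\ne0$ lies in a sum of subspaces
$\sum_{i=1}^rV_{i,1}\otimes\dots\otimes V_{i,J}$. Then for some $i$ we have
$u_j\in V_{i,j}$ for all but at most $r-1$ values of $j$.
\end{lemma}

\begin{proof}
Otherwise there are distinct $j(1),\dots,j(r)$ with
$u_{j(i)}\notin V_{i,j(i)}$. Choose functionals $\phi_j$ with $\phi_j(u_j)=1$
and with $\phi_{j(i)}=0$ on $V_{i,j(i)}$. Their tensor product annihilates the
sum but not the given vector.
\end{proof}

\section{Hadamard Graphs}

In this section $d=1$, $R\in\bz$ and $B\subset\bz$. Define isometries of $\cH$
by
\[
(T_0f)(b_1,b_2,\dots)=f(b_2,b_3,\dots),\qquad
T_\ell f=e_\ell\,T_0f\quad(\ell\in\bz).
\]
For $t\in\bz$ we have $T_\ell e_t=e_{Rt+\ell}$, so these are the operators of
\cite[(6.5)]{JP1}. For a subspace $E\subset\cH_{[1,k]}$ write
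$\cH(E)=E\otimes\cH_{(k,\infty)}$. The sign $\oplus$ always denotes an
orthogonal sum.

\begin{definition}
A \emph{Hadamard graph} of depth $k\ge0$ for $(R,B)$ is a finite directed
graph, with loops and multiple edges allowed, whose vertices are nonzero
subspaces of $\cH_{[1,k]}$ and whose edges carry integer labels, such that
every vertex $E$ satisfies
\begin{equation}\label{edge}
\cH(E)=\bigoplus_{E\xrightarrow{\ \ell\ }E'}T_\ell\,\cH(E').
\end{equation}
The sum runs over the edges leaving $E$. The graph is \emph{complete} if there
are finitely many real numbers $a_i$ and vertices $E_i$, not necessarily
distinct, with
\begin{equation}\label{root}
\cH=\bigoplus_ie_{a_i}\cH(E_i).
\end{equation}
\end{definition}

Both conditions are finite-dimensional. After cancelling the common tensor
factor they read
\begin{align}
E\otimes\cH_{\{k+1\}}&=\bigoplus_{E\xrightarrow{\ \ell\ }E'}
e_\ell^{[1,k+1]}\,T_0E',\label{edge2}\\
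\cH_{[1,k]}&=\bigoplus_ie_{a_i}^{[1,k]}E_i.\label{root2}
\end{align}

For $k=0$ the only vertex is $\bc$, and completeness is automatic. If $L$ is
the set of labels, \eqref{edge2} then says that
$N^{-1/2}(e(b\ell/R))_{b\in B,\ell\in L}$ is unitary. This is the definition of
a \emph{Hadamard triple} $(R,B,L)$, and \eqref{edge} becomes the Cuntz
relations of \cite[(6.7)]{JP1}. In general, \eqref{edge} says that the maps
$T_\ell\colon\cH(E')\to\cH(E)$ form a Cuntz--Krieger family \cite{CK} on the
external direct sum of the spaces $\cH(E)$.

\section{Rational Systems}

In this section the dimension is arbitrary and no lattice is given.

\begin{theorem}\label{rational}
Suppose that $\mu$ is spectral.
\begin{enumerate}
\item[(i)] For some $M\ge1$ the characteristic polynomial of $R^M$ has a
nonconstant factor in $\bq[x]$. In particular, $R$ has an algebraic eigenvalue.
\item[(ii)] If $R$ is a scalar, it is rational.
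\item[(iii)] If $d=1$, then $R\in\bq$ and $B\subset\alpha\bz$ for some
$\alpha>0$.
\end{enumerate}
\end{theorem}

The next lemma is the main step. It plays one remote digit against a fixed
finite part of the spectrum. This approach was prompted by the nonexistence
theorem for Fourier frames in \cite{PLT}.

\begin{lemma}\label{key}
Let $\Lam$ be a spectrum. There are an infinite set $\cK\subset\bn$ and points
$\lam_k\in\Lam$, $k\in\cK$, with the following property. Put
\[
X=\{\kappa\in\Lam:\text{level $k$ separates $\kappa$ and $\lam_k$ for all
large }k\in\cK\}.
\]
Then $0\in X$, and for every $J$,
\[
e_{\lam_k}^{[1,J]}\in\spn\{e_\kappa^{[1,J]}:\kappa\in X\}
\qquad\text{for all large }k\in\cK.
\]
\end{lemma}

\begin{proof}
For each $J\ge1$ fix an orthonormal basis $\mathcal B_J$ of $\cH_{[1,J]}$.
Choose a finite set $\Lam_J\subset\Lam$ such that the projection $P_J$ onto
$\spn\{e_\kappa:\kappa\in\Lam_J\}$ satisfies
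$\|(1-P_J)g\|^2\le8^{-J}N^{-3J-1}$ for all $g\in\mathcal B_J$. For $k>J$ put
$I=[1,J]\cup\{k\}$ and
\[
\varepsilon_{J,k}(\lam)=\sum_{g,u\in\mathcal B_J}
|\ip{(1-P_J)g}{u\,e_\lam^{I^c}}|^2 .
\]
For a unit vector $u\in\cH_I$ and $f\in\cH$, we have
$\ip{f}{u\,e_\lam^{I^c}}=\ip{h}{e_\lam^{I^c}}$ with $h\in\cH_{I^c}$ independent
of $\lam$ and $\|h\|\le\|f\|$. So \eqref{frame} gives
$\sum_{\lam\in\Lam}\varepsilon_{J,k}(\lam)\le8^{-J}$, uniformly in $k$. Hence
$\sum_\lam\sum_{J<k}4^J\varepsilon_{J,k}(\lam)<1$. By \eqref{mass} there is
$\lam_k\in\Lam\setminus\{0\}$ with
\[
\sum_{J<k}4^J\varepsilon_{J,k}(\lam_k)<w_k(\lam_k).
\]
As $w_k(\lam_k)>0$, it is level $k$ that separates $\lam_k$ and $0$. Since
$m(0)=1$ and $R^{*-k}\to0$, it follows that $|\lam_k|\to\infty$. Write
$y_{J,k}=e_{\lam_k}^{I^c}$. Then $0<w_k(\lam_k)\le|\ip1{y_{J,k}}|^2$, and so
\begin{equation}\label{small}
|\ip{(1-P_J)g}{u\,y_{J,k}}|\le2^{-J}\|g\|\,\|u\|\,|\ip1{y_{J,k}}|,
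\qquad g,u\in\cH_{[1,J]},\quad k>J.
\end{equation}

By a diagonal argument choose $\cK$ so that, for every $\kappa\in\Lam$ and
$j\in\bn$, each of the statements ``level $j$ separates $\kappa$ and $\lam_k$''
and ``level $k$ separates $\kappa$ and $\lam_k$'' is eventually true or
eventually false along $\cK$. Let $S_j\subset\cH_{\{j\}}$ be the orthogonal
complement of those $e_\kappa^{\{j\}}$ for which the first statement is
eventually true. Finitely many of these vectors determine $S_j$, so
$e_{\lam_k}^{\{j\}}\in S_j$ for all large $k\in\cK$. It therefore suffices to
show that $\ip gu=0$ whenever $u\in S_1\otimes\dots\otimes S_J$ and
$g\in\cH_{[1,J]}$ is orthogonal to all $e_\kappa^{[1,J]}$, $\kappa\in X$.

Take $k\in\cK$ large and consider
\[
\ip{P_Jg}{u\,y_{J,k}}=\sum_{\kappa\in\Lam_J}\ip g{e_\kappa}
\ip{e_\kappa}{u\,y_{J,k}} .
\]
If $\kappa\in X$, the first factor is zero. If $\kappa\notin X$, then
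$\kappa\ne\lam_k$, and these two points are separated at some level $j\ne k$.
For $j\le J$ this gives $e_\kappa^{[1,J]}\perp u$, and for $j>J$ it gives
$e_\kappa^{I^c}\perp y_{J,k}$. In both cases the second factor is zero. So the
sum vanishes. Since $\ip g{u\,y_{J,k}}=\ip gu\ip1{y_{J,k}}$, inequality
\eqref{small} yields
\[
|\ip gu|\le2^{-J}\|g\|\,\|u\| .
\]
Now let $J'>J$, and multiply $g$ and $u$ by the same unit vector of
$S_{J+1}\otimes\dots\otimes S_{J'}$. The hypotheses on $g$ and $u$ then hold
with $J'$ in place of $J$. Hence $|\ip gu|\le2^{-J'}\|g\|\,\|u\|$ for every
$J'$, and $\ip gu=0$.
\end{proof}

The next lemma controls the set $X$. On the line it says that $X$ is finite.

\begin{lemma}\label{algebraic}
Let $f_k(\zeta)=\sum_{b\in B}c_{k,b}\,e(a_{k,b}\cdot\zeta)$, $\zeta\in\bc^d$,
where each $c_{k,b}$ converges and each $a_{k,b}$ tends to $0$ as
$k\to\infty$. Then $Y=\{\zeta:f_k(\zeta)=0\text{ for all large }k\}$ is an
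algebraic set, and $f_k$ vanishes on all of $Y$ for all large $k$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the Noetherian local ring of germs of holomorphic
functions of $(c_b,a_b)_{b\in B}$ at the limit point, with maximal ideal
$\mathfrak m$. Let $\mathfrak a$ be the ideal of germs vanishing at
$(c_{k,b},a_{k,b})_b$ for all large $k$. Put
$F_\zeta=\sum_bc_b\,e(a_b\cdot\zeta)\in\mathcal O$. Then $\zeta\in Y$ if and
only if $F_\zeta\in\mathfrak a$. By Krull's intersection theorem,
$\mathfrak a=\bigcap_t(\mathfrak a+\mathfrak m^t)$. The image of $F_\zeta$ in
the finite-dimensional space $\mathcal O/(\mathfrak a+\mathfrak m^t)$ is a
polynomial function of $\zeta$. So $Y$ is algebraic.

The set $Y$ is the increasing union of the analytic sets
$\{f_k=0\text{ for all }k\ge k_0\}$. By Baire's theorem one of them contains a
nonempty relatively open part of each irreducible component of $Y$. By the
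identity theorem it contains $Y$.
\end{proof}

We use two classical theorems, neither of which is needed when $d=1$. The first
is a case of Ax's theorem \cite{Ax}: if linear forms $u_1,\dots,u_t$ have
pairwise nonconstant differences on an irreducible algebraic subset of $\bc^d$,
then $e(u_1),\dots,e(u_t)$ are linearly independent on that set. The second is
the Skolem--Mahler--Lech theorem \cite{Le}: the zero set of a complex linear
recurrence sequence is eventually periodic.

\begin{proof}[Proof of Theorem \ref{rational}]
Take $\cK$, $\lam_k$ and $X$ from Lemma \ref{key}. After passing to a
subsequence, Lemma \ref{algebraic} applies to
\[
f_k(\zeta)=\sum_{b\in B}e\bigl((\lam_k-\zeta)\cdot R^{-k}b\bigr),
\]
and $X\subset Y$. Let $Y_1,\dots,Y_r$ be the irreducible components of $Y$
which meet $X$, and pick $\kappa_i\in X\cap Y_i$. Put
\[
A_{i,b}=\{j\in\bn:\zeta\cdot R^{-j}b\text{ is constant for }\zeta\in Y_i\}.
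\]
This is the common zero set of finitely many linear recurrence sequences. So
there are $j_0$ and $M$ such that, for $j\ge j_0$, membership in each $A_{i,b}$
depends only on $j$ modulo $M$. Let $J=j_0+2drM$, and fix a large $k\in\cK$.

Let $V_{i,j}=\spn\{e_\kappa^{\{j\}}:\kappa\in X\cap Y_i\}$. By Lemmas \ref{key}
and \ref{tensor} there is an $i$ with $e_{\lam_k}^{\{j\}}\in V_{i,j}$ for all
$j\le J$, apart from at most $r-1$ exceptional values. If $j\in A_{i,b}$, every
$v\in V_{i,j}$ satisfies $v(b)=e(\kappa_i\cdot R^{-j}b)\,v(0)$. With
$\xi=\lam_k-\kappa_i$ we conclude that
\begin{equation}\label{integers}
\xi\cdot R^{-j}b\in\bz\qquad\text{if $j\le J$ is not exceptional and }
j\in A_{i,b}.
\end{equation}

The function $f_k$ vanishes on $Y_i$. By Ax's theorem, those of its terms which
are constant on $Y_i$ add up to zero:
\[
\sum_{b\,:\,k\in A_{i,b}}e(\xi\cdot R^{-k}b)=0 .
\]
This sum includes $b=0$. Hence some $b$ has $k\in A_{i,b}$ and
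$\xi\cdot R^{-k}b\ne0$. The sequence $u_t=\xi\cdot R^{-k+Mt}b$, $t\in\bz$, is
therefore not zero. By \eqref{integers} and the choice of $J$, it has $2d$
consecutive integer terms. Its minimal polynomial divides the characteristic
polynomial of $R^M$, so it has degree $s\le d$. The coefficients of the minimal
polynomial are obtained from any $2s$ consecutive terms by solving a
nonsingular Hankel system, so they are rational. This proves (i).

If $R$ is a scalar, each $A_{i,b}$ is empty or all of $\bn$. We may take $M=1$,
and $R=u_{t+1}/u_t$ is rational. This proves (ii).

If $d=1$, then $Y\ne\bc$ because $f_k(\lam_k)=N$. So $Y_i$ is a point, and
$A_{i,b}=\bn$ for every $b$. Since $\xi\ne0$, \eqref{integers} gives (iii).
\end{proof}

\section{Integral Systems}

From now on $d=1$. Scaling $B$ does not affect spectrality, so by Theorem
\ref{rational} we may assume
\begin{equation}\label{normal}
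R\in\bq,\qquad 0\in B\subset\bz,\qquad\gcd B=1 .
\end{equation}
Then $m$ has period one, and $|m|<1$ off $\bz$. The real zero set $Z$ of $m$
consists of a finite number $K$ of cosets of $\bz$. Let $M$ now denote a common
denominator of the rational points of $Z$.

For $r\in\bn\cup\{\infty\}$, call $\Lam\ni0$ an \emph{$r$-spectrum} if
$\{e_\lam^{[1,r]}\}_{\lam\in\Lam}$ is an orthonormal basis of $\cH_{[1,r]}$.
For such a set we consider only separating levels $j\le r$. An
$\infty$-spectrum is a spectrum of $\mu$. For finite $r$, an $r$-spectrum
exists precisely when
\[
B_r=B+RB+\dots+R^{r-1}B
\]
has $N^r$ elements and its uniform measure is spectral.

\begin{theorem}\label{necessary}
Assume \eqref{normal}.
\begin{enumerate}
\item[(i)] If $\mu$ is spectral, then $R\in\bz$.
\item[(ii)] Let $R\in\bz$. There are integers $k$ and $r_0$, computable from
$(R,B)$, such that the existence of an $r$-spectrum with $r_0\le r\le\infty$
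implies the existence of a complete Hadamard graph of depth $k$.
\end{enumerate}
\end{theorem}

With the digits now integral, part (i) is the theorem of Lu \cite{Lu}, stated
there for $R>1$. Only its rational case is needed, and we include a proof. As
in \cite{Lu}, we first split the spectrum into finitely many cosets of $\bq$
and bound the denominators. We then use the Fourier decay method of
\cite{Da,DaHL,AW}.

\begin{lemma}\label{height}
Let $\Lam$ be an $r$-spectrum. There is $n_0$ such that every level separating
two points of $\Lam$ with irrational difference is at most $n_0$. If
$R\in\bz$, then $n_0$ can be computed from $(R,B)$ alone.
\end{lemma}

\begin{proof}
The real numbers $\xi$ with $e(\xi)$ algebraic form a vector space over $\bq$
which contains $Z$ and $\Lam$. Let $h(\xi)$ be the absolute logarithmic height
of $e(\xi)$. It is subadditive, $h(t\xi)=|t|h(\xi)$ for $t\in\bq$, and by
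Kronecker's theorem it vanishes exactly on $\bq$. We may assume that some
$\kappa,\kappa'\in\Lam$ have irrational difference. Let $h_-$ and $h_+$ be the
least and the greatest value of $h$ on $Z\setminus\bq$. Choose an integer $c$
with $|R|^ch_->2h_+$.

Suppose that $\lam\in\Lam$ and $h(\lam-\kappa)\ge2h(\kappa-\kappa')$. Write
$\lam-\kappa=R^jz$ and $\lam-\kappa'=R^{j'}z'$ with $z,z'\in Z$. The heights of
the two differences agree within a factor of two. So $z,z'$ are irrational and
$|j-j'|<c$. In
\[
0<h(\kappa-\kappa')=|R|^j\,h(z-R^{j'-j}z')
\]
the last factor has finitely many possible values, so $j$ is bounded. Thus $h$
is bounded on $\Lam-\Lam$, and there is a largest level $n$ separating a pair
with irrational difference.

Now let $R\in\bz$, and choose $\kappa,\kappa'$ to be such a pair at level $n$.
For any $\lam\in\Lam$, one of $\lam-\kappa$ and $\lam-\kappa'$ has height at
least $\frac12|R|^nh_-$. It then lies in $R^jZ$ for some $j$ with $n-c<j\le n$.
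If $n>c$, it follows that $\Lam$ meets at most $2cK$ cosets of $R^{n-c}\bz$.
The vectors $e_\lam^{[1,n-c]}$ depend only on these cosets and span
$\cH_{[1,n-c]}$. Hence $N^{n-c}\le2cK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{necessary}\,{\rm(i)}]
Suppose that $R=q/s$ in lowest terms with $s>1$, and that $\Lam$ is a spectrum.

\emph{Decay.} There are $C,\gamma>0$ with
\begin{equation}\label{decay}
|\hat\mu(\eta)|^2\le C(\log|\eta|)^{-\gamma},\qquad|\eta|\ge2 .
\end{equation}
To see this, write a large $\eta$ as $xR^{n+1}$ with $1\le|x|<|R|$. The product
for $\hat\mu(\eta)$ contains the factors $m(xR^i)$, $0\le i\le n$. Call $i$
\emph{good} if $xR^i$ is within $1/(2|q|)$ of an integer $a_i$, which is then
nonzero. If $i$ and $i+1$ are good, then $|sa_{i+1}-qa_i|<1$, so
$sa_{i+1}=qa_i$. If all of $i,\dots,i'$ are good, then $s^{i'-i}$ divides
$a_i$, so $s^{i'-i}\le2|R|^{i+1}$. Hence, for a constant $A$, every interval
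$[i,Ai]$ with $i\ge1$ contains an index which is not good. The number of such
indices up to $n$ is at least a constant times $\log n$. At each of them
$|m(xR^i)|$ is bounded by a constant less than one. This proves \eqref{decay}.

\emph{Denominators.} By Lemma \ref{height}, $\Lam$ meets finitely many cosets
of $\bq$. Fix distinct $\kappa,\kappa'\in\Lam$ in one coset. Any third point
$\lam\in\Lam$ of that coset has $M(\lam-\kappa)\in R^j\bz$ and
$M(\lam-\kappa')\in R^{j'}\bz$ for some $j,j'\ge1$. Then $q^{\min(j,j')}$
divides the numerator of $M(\kappa-\kappa')$, so $\min(j,j')$ is bounded.
Consequently all rational differences in $\Lam$ have a common denominator $M'$,
which we take to be a multiple of $M$. If a pair with rational difference
$\delta$ is separated at level $j$, then $M'\delta\in\bz\cap R^j\bz=q^j\bz$.
So $|\delta|\ge|q|^j/M'$.

\emph{Conclusion.} Let $\Lam(k)=\{\lam\in\Lam:|\lam|<|q|^k/(2M')\}$. For
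$k>n_0$, any two points of $\Lam(k)$ are separated at a level below $k$. Take
$n$ large. Then $w_n=0$ on $\Lam(n)\setminus\{0\}$. For $k\ge n$ the vectors
$e_\lam^{[1,k]}$, $\lam\in\Lam(k)$, are orthonormal. Bessel's inequality,
summed over an orthonormal basis of $\cH_{\{n\}}$, gives
\begin{equation}\label{bessel}
\sum_{\lam\in\Lam(k)}\ \prod_{j\le k,\ j\ne n}|m(R^{-j}\lam)|^2\le N .
\end{equation}
Define $\theta>0$ by $|R|^{2\theta}=s$, and put $k_0=n$,
$k_{i+1}=\lceil(1+\theta)k_i\rceil$. For
$\lam\in\Lam(k_{i+1})\setminus\Lam(k_i)$ we have
$|R^{-k_{i+1}}\lam|\ge s^{k_i/2}/(2M'|R|)$. Moreover, $w_n(\lam)$ is the
product in \eqref{bessel}, with $k=k_{i+1}$, multiplied by
$|\hat\mu(R^{-k_{i+1}}\lam)|^2$. So \eqref{mass} and \eqref{decay} give
\[
N-1\le C'\sum_{i\ge0}k_i^{-\gamma}\le C''n^{-\gamma},
\]
with constants independent of $n$. This is false for large $n$.
\end{proof}

The graph comes from the following lemma. It says that the subspace belonging
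to a residue class modulo $R^j$ is determined by the first $j+k$ digits.

\begin{lemma}\label{local}
Let $R\in\bz$. There is an integer $k$, computable from $(R,B)$, with the
following property. If $\Lam$ is an $r$-spectrum, $j\ge0$, $j+k\le r$, and $A$
is a coset of $R^j\bz$ in $\br$, then the closed span $U(A)$ of
$\{e_\lam^{[1,r]}:\lam\in\Lam\cap A\}$ equals $F\otimes\cH_{(j+k,r]}$ for some
$F\subset\cH_{[1,j+k]}$.
\end{lemma}

\begin{proof}
Write $M=M_1M_2$, where $M_1$ divides a power $R^a$ and $M_2$ is prime to $R$.
Put $j_0=\max(n_0,M_2)$ and $k=j_0+a$.

First let $j\ge j_0$ and $j+a\le r$, and let $G$ be a coset of
$R^jM_2^{-1}\bz$. A rational difference separated at a level $\ge j+a$ belongs
to $R^jM_2^{-1}\bz$. Together with Lemma \ref{height}, this shows that every
point of $\Lam\cap G$ is separated from every point of $\Lam\setminus G$ at a
level $\le j+a$. Let $F_G=\spn\{e_\lam^{[1,j+a]}:\lam\in\Lam\cap G\}$. The
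basis vectors indexed by $\Lam\cap G$ lie in $F_G\otimes\cH_{(j+a,r]}$, and the
others are orthogonal to this space. Hence $U(G)=F_G\otimes\cH_{(j+a,r]}$.

The set $G$ is the union of the cosets $A_\nu=x_\nu+R^j\bz$, where
$x_\nu=x_0+\nu R^j/M_2$ and $0\le\nu<M_2$. The vector $e_\lam^{[1,j]}$ is the
same for all $\lam\in A_\nu$. So
\[
U(G)=\bigoplus_\nu U(A_\nu),\qquad U(A_\nu)=e_{x_\nu}^{[1,j]}\otimes W_\nu,
\]
with closed subspaces $W_\nu\subset\cH_{(j,r]}$. For $\nu\ne\nu'$ and
$1\le i\le j$, the number $R^{-i}(x_\nu-x_{\nu'})$ is not an integer. Since
$0\in B$ and $\gcd B=1$, the vectors $e_{x_\nu}^{\{i\}}$ and
$e_{x_{\nu'}}^{\{i\}}$ are not proportional. As $j\ge M_2$, Lemma \ref{tensor}
shows that the vectors $e_{x_\nu}^{[1,j]}$ are linearly independent.

The space $U(G)$ is invariant under all bounded operators on the factor
$\cH_{(j+a,r]}$. By linear independence, so is each $W_\nu$. Therefore
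$U(A_\nu)=F_\nu\otimes\cH_{(j+a,r]}$ for some $F_\nu\subset\cH_{[1,j+a]}$. This
proves the lemma for $j\ge j_0$. For $j<j_0$, write $A$ as a finite union of
cosets of $R^{j_0}\bz$ and use $j_0+a\le j+k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{necessary}\,{\rm(ii)}]
Take $k$ from Lemma \ref{local}. Let $\cF_0$ be the set of nonzero subspaces of
$\cH_{[1,k]}$ spanned by vectors $e_t^{[1,k]}$ with $t\in\bz$. It is finite,
because these vectors depend only on $t$ modulo $R^k$. Let $\cF_{n+1}$ consist
of those $E\in\cF_0$ which have a decomposition \eqref{edge2} with integer
labels and with all $E'\in\cF_n$. These sets decrease, so for $n\ge|\cF_0|$
they equal one set $\cF_*$. Choosing a decomposition for each element makes
$\cF_*$ the vertex set of a Hadamard graph. Put $r_0=k+|\cF_0|$.

Let $\Lam$ be an $r$-spectrum with $r\ge r_0$. For $x\in\br$ define
\[
E(j,x)=\spn\{e_t^{[1,k]}:t\in\bz,\ x+R^jt\in\Lam\}.
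\]
For $A=x+R^j\bz$, the space $F$ of Lemma \ref{local} must be the span of the
$e_\lam^{[1,j+k]}$ with $\lam\in\Lam\cap A$. That is,
$F=e_x^{[1,j+k]}T_0^jE(j,x)$. Suppose $j+k+1\le r$. Splitting $A$ into cosets
of $R^{j+1}\bz$ splits $U(A)$ orthogonally. Cancelling the factor
$\cH_{(j+k+1,r]}$ and the isometry $e_x^{[1,j+k+1]}T_0^j$, we get
\[
E(j,x)\otimes\cH_{\{k+1\}}=\bigoplus_{\ell=0}^{|R|-1}
e_\ell^{[1,k+1]}\,T_0E(j+1,x+R^j\ell).
\]
By induction on $n$, every nonzero $E(j,x)$ with $j+k+n\le r$ belongs to
$\cF_n$. In particular, every nonzero $E(0,x)$ belongs to $\cF_*$. Finally,
splitting $\Lam$ into cosets of $\bz$ gives
$\cH_{[1,k]}=\bigoplus_xe_x^{[1,k]}E(0,x)$. This is \eqref{root2}, so the graph
is complete. It also shows that $\Lam$ meets at most $N^k$ cosets of $\bz$.
\end{proof}

\section{Bases of Exponentials}

We can now state the classification.

\begin{theorem}\label{main}
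Let $R\in\br$ with $|R|>1$, let $B\subset\br$ have $N\ge2$ elements including
$0$, and let $(p_b)$ be positive probability weights. The invariant measure
$\mu$ is spectral if and only if
\begin{enumerate}
\item[(i)] $p_b=1/N$ for all $b$;
\item[(ii)] $R\in\bz$;
\item[(iii)] $B=\alpha B'$ with $\alpha>0$, $B'\subset\bz$ and $\gcd B'=1$; and
\item[(iv)] $(R,B')$ has a complete Hadamard graph.
\end{enumerate}
There is an algorithm which decides {\rm(iv)} from $(R,B')$. Moreover,
{\rm(iv)} holds if $(R,B')$ has an $r$-spectrum for infinitely many finite $r$.
\end{theorem}

Necessity has been proved in Lemma \ref{uniform} and Theorems \ref{rational}
and \ref{necessary}, and the last sentence follows from Theorem
\ref{necessary}(ii). For sufficiency, assume \eqref{normal} with $R\in\bz$, and
fix a complete Hadamard graph of depth $k$. We build a spectrum in stages. This
scheme, and the use of the periodic zero set below, come from \cite{DHL}; see
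also \cite{AL}. In our setting the periodic zero set need not be empty.

For a path $w$ with labels $\ell_1,\dots,\ell_n$, write $|w|=n$, let $E_w$ be
its final vertex, and put $\ell_w=\ell_1+R\ell_2+\dots+R^{n-1}\ell_n$. If
$u\in R^k\bz$, then $e_u$ does not depend on the first $k$ digits, so
$e_u\cH(E)=\cH(E)$. Iterating \eqref{edge} therefore gives
\begin{equation}\label{paths}
\cH(E)=\bigoplus_{|w|=n}e_{u+\ell_w}T_0^n\cH(E_w),\qquad u\in R^k\bz,
\end{equation}
where $w$ runs over the paths starting at $E$. Define
\[
S(E)=\{\ell_w:w\text{ starts at }E,\ |w|=k\}+R^k\bz .
\]
The case $n=k$ of \eqref{paths} shows that $e_t^{[1,k]}\in E$, and hence
$e_t\in\cH(E)$, for every $t\in S(E)$.

\begin{lemma}\label{capture}
There is $c\in(0,1)$ such that for every vertex $E$, every $g\in E$ and every
$\eta\in\br$, some $t\in S(E)$ satisfies
$|\ip{g\,e_\eta^{(k,\infty)}}{e_t}|^2\ge c\|g\|^2$.
\end{lemma}

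\begin{proof}
The inner product is unchanged when the same element of $R^k\bz$ is added to
$\eta$ and $t$. So we may restrict to the compact set where $\|g\|=1$ and
$|\eta|\le|R|^k$. By continuity it suffices to show that the unit vector
$f=g\,e_\eta^{(k,\infty)}$ is not orthogonal to all $e_t$, $t\in S(E)$. Suppose
that it is.

Let $\cZ=\{\xi\in\br:\hat\mu(\xi+i)=0\text{ for all }i\in\bz\}$. Since
$\hat\mu$ is entire, $\cZ$ is a finite union of cosets of $\bz$. It does not
meet $\bz$. So $|m|\le\vartheta$ on $\cZ$ for some $\vartheta\in(0,1)$. For a
path $w$ from $E$ of length $n\ge k$, put
\[
\gamma_w=\ip g{e_{\ell_w}^{[1,k]}}\prod_{k<j\le n}m(R^{-j}(\eta-\ell_w)).
\]
Take $u=0$ in \eqref{paths}. The summand indexed by $w$ lies in
$e_{\ell_w}^{[1,n]}\otimes\cH_{(n,\infty)}$, and the projection of $f$ onto the
latter space has norm $|\gamma_w|$. Hence $1\le\sum_{|w|=n}|\gamma_w|^2$.

For $i\in\bz$ the point $t=\ell_w+R^ni$ lies in $S(E)$, and
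\[
0=\ip f{e_t}=\gamma_w\,\hat\mu(R^{-n}(\eta-\ell_w)-i).
\]
So $\gamma_w\ne0$ implies $R^{-n}(\eta-\ell_w)\in\cZ$. The same applies to the
initial segments of $w$ of length at least $k$, whose numbers $\gamma$ are
partial products of $\gamma_w$. Thus $R^{-j}(\eta-\ell_w)\in\cZ$ for
$k\le j\le n$, and $|\gamma_w|\le\vartheta^{n-k}$.

It also follows that, among the paths with $\gamma_w\ne0$, the number $\ell_w$
takes at most $|\cZ/\bz|$ values modulo $R^n$. The summands in \eqref{paths}
with a given value $\ell$ have the form
$e_\ell^{[1,n]}\otimes F_w\otimes\cH_{(n+k,\infty)}$, with nonzero mutually
orthogonal subspaces $F_w\subset\cH_{(n,n+k]}$. So there are at most $N^k$ of
them. Altogether $1\le N^k|\cZ/\bz|\,\vartheta^{2(n-k)}$, which is false for
large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove sufficiency and decidability.

\emph{Cells.} A \emph{cell} of order $n$ is a space $e_aT_0^n\cH(E)$, together
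with the real number $a$ and the vertex $E$ which define it. Its
\emph{admissible} frequencies are the points of $a+R^nS(E)$. Their exponentials
lie in the cell. A \emph{configuration} is an orthogonal decomposition of $\cH$
into finitely many cells of the same order, some of which are marked with one
admissible frequency each. The marks give an orthonormal set of exponentials.
By \eqref{root} there is a configuration with no marks.

A configuration of order $n$ can be refined to any order $n+n'$ with the same
marks. Indeed, split each unmarked cell by \eqref{paths} with $u=0$. For a cell
with vertex $E$ and mark $a+R^nt$, choose a path $ww'$ from $E$ with $|w|=n'$,
$|w'|=k$ and $\ell_{ww'}\equiv t\pmod{R^k}$. This is possible because
$t\in S(E)$ and every vertex has an outgoing edge. Split the cell by
\eqref{paths} with $u=t-\ell_{ww'}$. Since
\[
a+R^nt=a+R^n(u+\ell_w)+R^{n+n'}\ell_{w'},
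\]
the old mark is admissible for the new cell indexed by $w$.

\emph{Projections.} Let $f\in\cH_{[1,n]}$, and let $P$ be the projection onto a
cell $e_aT_0^n\cH(E)$. Put $\gamma=\ip f{e_a^{[1,n]}}$ and $\eta=-R^{-n}a$. Let
$g$ be the projection of $e_\eta^{[1,k]}$ onto $E$. For $h\in\cH(E)$,
\[
\ip f{e_aT_0^nh}=\gamma\ip{e_\eta}h=\gamma\ip{g\,e_\eta^{(k,\infty)}}h .
\]
Hence $\|Pf\|=|\gamma|\,\|g\|$. Every admissible $\lam$ has
$e_\lam^{[1,n]}=e_a^{[1,n]}$. Using Lemma \ref{capture} for the second line, we
obtain
\begin{align}
\|Pf\|&\le|\ip f{e_\lam^{[1,n]}}|&&\text{for every admissible }\lam,
\label{every}\\
c\|Pf\|^2&\le|\ip f{e_\lam}|^2&&\text{for some admissible }\lam.\label{some}
\end{align}

\emph{Adding marks.} Take a configuration and a vector $\phi\in\cH$. Let $f$ be
the component of $\phi$ orthogonal to the marked exponentials, and suppose
$f\ne0$. Refine the configuration to a large order $n$, and let $f_n$ be the
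projection of $f$ onto $\cH_{[1,n]}$. Then $f_n\to f$. For each of the finitely
many marks $\lam$ we have $\ip{f_n}{e_\lam^{[1,n]}}\to\ip f{e_\lam}=0$. By
\eqref{every}, the projection of $f_n$ onto the marked cells tends to zero.

Mark each of the other cells with a frequency satisfying \eqref{some} for
$f_n$. The projection of $f_n$ onto the new exponentials has squared norm at
least $c\|f\|^2-o(1)$, and so does that of $f$. For large $n$, the squared
distance from $\phi$ to the span of the marked exponentials has thus been
multiplied by a factor of at most $1-c/2$.

Repeat this step along a sequence in which each member of a countable dense
subset of $\cH$ occurs infinitely often. The union of all the marks is a
spectrum.

\emph{The algorithm.} By what has just been shown and the proof of Theorem
\ref{necessary}(ii), condition (iv) holds if and only if \eqref{root2} has a
solution with $E_i\in\cF_*$, for the computable depth $k$ of Lemma \ref{local}.
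The set $\cF_*$ is found by a finite search: in \eqref{edge2} there are at most
$N^{k+1}$ summands, and the labels matter only modulo $R^{k+1}$.

In \eqref{root2} there are at most $N^k$ summands, the $a_i$ matter only modulo
$R^k$, and we may take $a_1=0$. Each $E_i$ contains some $e_t^{[1,k]}$ with
$t\in\bz$. Orthogonality to the first summand therefore puts every other $a_i$
in $\bz+\bigcup_{1\le j\le k}R^jZ$. This set is finite modulo $R^k$. So
finitely many identities have to be tested, and each is a problem of linear
algebra over explicitly given algebraic numbers.
\end{proof}

\section{Examples}

We write $v_p$ for the $p$-adic valuation. The finite spectra in 7.2 and 7.3
are of the type constructed by \L aba \cite{La}.

\subsection{A Graph of Depth One}
The example of \cite{DJ} is $R=4$, $B=\{0,1,8,9\}$, where $\mu$ is normalized
Lebesgue measure on $[0,1]\cup[2,3]$. Two digits are congruent modulo $4$, so
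there is no Hadamard triple. Let $E$ be the space of functions of $b_1$ modulo
$4$. Then $\cH(E)$ consists of the functions of period one, and has the
orthonormal basis $\{e_t\}_{t\in\bz}$. We have
\[
\cH(E)=\bigoplus_{\ell=0}^3T_\ell\cH(E),\qquad
\cH=\cH(E)\oplus e_{1/4}\cH(E).
\]
This is a complete Hadamard graph with one vertex and four loops.

\subsection{Prime Powers}
Assume \eqref{normal} with $|R|=p^a$, $p$ prime, and let
$S=\{i\ge1:m(p^{-i})=0\}$. \emph{Then $\mu$ is spectral if and only if
$N=p^{|S|}$ and the elements of $S$ are incongruent modulo $a$.}

Suppose that the condition holds. Consider the $N^r$ numbers
$\sum_{i\in S}\sum_{0\le j<r}\delta_{ij}p^{-i-aj}$ with $0\le\delta_{ij}<p$.
The difference $\xi$ of two of them has denominator $p^{i+aj}$ for some such
$i$ and $j$, so $m(R^j\xi)=0$. Multiplied by $R^r$, they form an $r$-spectrum,
and Theorem \ref{main} applies.

Conversely, let $\Lam$ be a spectrum, and let $S$ occupy $t$ classes modulo
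$a$. The cyclotomic polynomials of orders $p^i$, $i\in S$, divide
$\sum_bz^{b-\min B}$ and take the value $p$ at $z=1$. So
$p^t\le p^{|S|}\le N$. A nonzero integer difference in $\Lam$ has valuation
$aj-i$ with $i\in S$, and $\Lam$ meets finitely many cosets of $\bz$. Hence
$\Lam$ meets $O(p^{tn})$ cosets of $R^n\bz$. It must meet at least
$\dim\cH_{[1,n]}=N^n$ of them. So $N\le p^t$, and the condition follows.

\subsection{A Spectral Measure without Product Form}
If $(Q,D)$ belongs to a product-form Hadamard triple as defined in \cite{AHL},
then in particular there are finite sets $A,D_a\subset\bz$ such that
\begin{equation}\label{pf}
\begin{gathered}
D=\bigcup_{a\in A}(a+QD_a),\qquad\text{all $D_a$ have the same size, and}\\
\text{for each $a$, the sums $a'+b$, $(a',b)\in A\times D_a$, are incongruent
modulo $Q$.}
\end{gathered}
\end{equation}
The modified \L aba--Wang conjecture asserts that if $\mu$ is spectral, then
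$(R^n,\alpha B_n)$ belongs to such a triple for some $n\ge1$ and $\alpha>0$.

Our example makes three mutually exclusive changes to a direct sum, one for
each of three primes, in the spirit of Szab\'o's factorizations \cite{Sz}. Let
$R=210^{100}$. Define six positive integers, with no prime factors other than
$2,3,5,7$, by their valuations:
\[
\begin{array}{c|rrrr}
 &v_2&v_3&v_5&v_7\\\hline
x_2&210&2020&2020&2020\\
x_3&2030&210&2030&2030\\
x_5&2050&2050&210&2050\\
y_2&210&160&1060&1060\\
y_3&1070&210&170&1070\\
y_5&80&1080&210&1080
\end{array}
\]
Put $z_{p,c}=y_p$ if $c=p$, and $z_{p,c}=x_p$ otherwise. Let
\[
B=\bigl\{c+\epsilon_2z_{2,c}+\epsilon_3z_{3,c}+\epsilon_5z_{5,c}:
c,\epsilon_p\in\bz,\ 0\le c<7,\ 0\le\epsilon_p<p\bigr\}.
\]

\begin{theorem}\label{counter}
The set $B$ has $210$ elements, and the equal-weight measure of $(R,B)$ is
spectral. There are no $n\ge1$ and real $\alpha\ne0$ for which
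$(Q,D)=(R^n,\alpha B_n)$ satisfies \eqref{pf}. Hence the modified
\L aba--Wang conjecture is false.
\end{theorem}

\begin{proof}
Take two different strings of $r$ parameter choices, with digits $b_j$ and
$b_j'$, $0\le j<r$. We split $\Delta=\sum_jR^j(b_j-b_j')$ into \emph{terms}. If
$c\ne c'$ at position $j$, then $R^j(b_j-b_j')$ is a single term, of
\emph{type} $7$. If $c=c'$, there is a term
$R^j(\epsilon_p-\epsilon_p')z_{p,c}$, of type $p$, for each $p$ with
$\epsilon_p\ne\epsilon_p'$. Put $a_2=a_3=a_5=210$ and $a_7=0$. A term of type
$p$ at position $j$ has $v_p=a_p+100j$.

More generally, for each of the four primes $p$, a term at position $j$ has
\begin{equation}\label{val}
v_p\in\omega+100j+\{0,1,2\}.
\end{equation}
Here $\omega=0$ for a term of type $7$. For any other term, $\omega$ is the
entry in column $p$ for its generator. In each column, the distinct entries
together with $0$ are multiples of $10$ which are incongruent modulo $100$, and
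generators of different types have different entries. So different terms have
different valuations, and
\begin{equation}\label{min}
v_p(\Delta)\text{ is the least value of $v_p$ on the terms of }\Delta,
\qquad p\in\{2,3,5,7\}.
\end{equation}
In particular $\Delta\ne0$, so $|B_r|=210^r$. Also $0,1\in B$.

\medskip
\emph{Claim 1. There are $p\in\{2,3,5,7\}$ and $0\le j<r$ with
$v_p(\Delta)=a_p+100j$.}

Suppose not. Then, for every type $p$ which occurs, the term with the least
$v_p$ has another type. Following these terms, we obtain a cycle
$\tau\to\tau'\to\cdots$ of two, three or four terms of distinct types. An arrow
$\tau\to\tau'$ means that $v_p(\tau)<v_p(\tau')$, where $p$ is the type of
$\tau'$. If the two terms have positions $j$ and $j'$, then \eqref{val} gives
\[
100(j'-j)\ge\omega-a_p .
\]
The right side is always at least $-210$, and it is at least $850$ if
$\omega\ge1060$. The left sides add up to zero around the cycle. So no arrow
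has $\omega\ge1060$. By the table, no arrow enters type $7$, and the cycle is
$y_2\to y_3\to y_5\to y_2$. The positions of these terms satisfy
\[
j_3\ge j_2,\qquad j_5\ge j_3,\qquad j_2\ge j_5-1 .
\]
But the three positions are distinct, because $c$ equals $2$, $3$ and $5$
there. This contradiction proves the claim.

Let $L$ be the family of the $210^r$ numbers
$\sum_p\sum_{0\le j<r}\delta_{pj}\,p^{-a_p-100j-1}$, where $0\le\delta_{pj}<p$.
Then
\[
\sum_{\ell\in L}e(\ell\Delta)
=\prod_{p,j}\ \sum_{\delta=0}^{p-1}e(\delta\Delta\,p^{-a_p-100j-1})=0
\]
by Claim 1. So the square matrix $(e(\ell x))_{x\in B_r,\ell\in L}$ is a
multiple of a unitary matrix, and $R^rL$ is an $r$-spectrum. By Theorem
\ref{main}, $\mu$ is spectral.

\medskip
\emph{Claim 2. Let $\alpha$ be a nonzero integer and let $r$ be large. The
nonempty fibres of the map $B^r\to\bz/R^r\bz$,
$(b_j)\mapsto\alpha\sum_jR^jb_j$, do not all have the same size.}

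For an integer $x\ne0$ put
$o(x)=\min_{p\in\{2,3,5,7\}}\lfloor v_p(\alpha x)/100\rfloor$. Thus $R^i$
divides $\alpha x$ exactly when $i\le o(x)$. Take $r\ge\max_po(x_p)$, and
suppose that the fibres have equal size. By \eqref{min}, the fibres are the
Cartesian products, over $1\le i\le r$, of classes of $B$ under the relations
$R^i\mid\alpha(b-b')$. So for each such $i$ these classes have equal size.

Since $y_p$ divides $x_p$, we have $o(y_p)\le o(x_p)$. Suppose that
$o(y_p)<o(x_p)=i$. Digits with different values of $c$ have
$o(b-b')\le o(y_p)$, so they lie in different classes. By \eqref{min}, the
class of the digit $c$ therefore has size
\[
\prod_{p'\in\{2,3,5\}}
\#\{0\le\epsilon<p':R^i\mid\alpha\epsilon z_{p',c}\}.
\]
Compare $c=0$ with $c=p$. The factors with $p'\ne p$ agree. The remaining
factor equals $p$ for $c=0$, and is less than $p$ for $c=p$. This is a
contradiction, so $o(y_p)=o(x_p)$ for $p=2,3,5$.

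In every column other than $p$, the entry of $x_p$ exceeds that of $y_p$ by
more than $100$. So the minimum defining $o(x_p)$ is attained in column $p$,
and
\[
o(y_p)=o_p:=\lfloor(v_p(\alpha)+210)/100\rfloor .
\]
The entries $160$, $170$ and $80$ now give $o_2\le o_3$, $o_3\le o_5$ and
$o_5\le o_2-1$. This contradiction proves the claim.

\medskip
Finally, suppose that $(Q,D)=(R^n,\alpha B_n)$ satisfies \eqref{pf}. Then
$\alpha\in\bz$, because $1\in B_n$. Consider a string of $t$ digits $u_j+Qd_j$
of $D$, with $u_j\in A$ and $d_j\in D_{u_j}$. The residue of
$\sum_{0\le j<t}Q^j(u_j+Qd_j)$ modulo $Q^t$ determines in turn
\[
u_0,\quad(d_0,u_1),\quad\dots,\quad(d_{t-2},u_{t-1}),
\]
and it does not depend on $d_{t-1}$. So, for every $t$, all nonempty fibres
have the common size of the sets $D_a$. This contradicts Claim 2 with $r=nt$.
\end{proof}

\section{Concluding Remarks}

In higher dimensions, spectrality does not make the whole system arithmetic.
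Take $R=\operatorname{diag}(4,\beta)$ with any $\beta>1$, and
$B=\{(j,t_j):0\le j\le3\}$ with $t_0=0$ and arbitrary real $t_1,t_2,t_3$. The
first coordinate of \eqref{coding} is uniform on $[0,1]$ and determines the
digits, so $\bz\times\{0\}$ is a spectrum. Thus Theorem \ref{rational}(i)
cannot be extended to all eigenvalues, and the digits need not lie in a lattice
even when $R$ is a scalar. For $d\ge2$ we have not proved that a scalar $R$
must be an integer, and we do not claim a classification.

Theorem \ref{main} does not assert that the digits tile the integers, a
question tied to Fuglede's conjecture in cyclic groups. The criterion and the
algorithm do not depend on that conjecture. No attempt has been made to make
the algorithm efficient.

\begin{thebibliography}{DaHL}

\bibitem[AHL]{AHL} L.-X. An, X.-G. He and C.-K. Lai, \emph{Classification of
spectral self-similar measures with four-digit elements}, arXiv:2209.05619.

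\bibitem[AL]{AL} L.-X. An and C.-K. Lai, \emph{Product-form Hadamard triples
and its spectral self-similar measures}, Adv. Math. \textbf{431} (2023),
109257.

\bibitem[AW]{AW} L.-X. An and C. Wang, \emph{On self-similar spectral
measures}, J. Funct. Anal. \textbf{280} (2021), 108821.

\bibitem[Ax]{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math.
\textbf{93} (1971), 252--268.

\bibitem[CK]{CK} J. Cuntz and W. Krieger, \emph{A class of $C^*$-algebras and
topological Markov chains}, Invent. Math. \textbf{56} (1980), 251--268.

\bibitem[Da]{Da} X.-R. Dai, \emph{When does a Bernoulli convolution admit a
spectrum?}, Adv. Math. \textbf{231} (2012), 1681--1693.

\bibitem[DaHL]{DaHL} X.-R. Dai, X.-G. He and K.-S. Lau, \emph{On spectral
$N$-Bernoulli measures}, Adv. Math. \textbf{259} (2014), 511--531.

\bibitem[DC]{DC} Q.-R. Deng and J.-B. Chen, \emph{Uniformity of spectral
self-affine measures}, Adv. Math. \textbf{380} (2021), 107568.

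\bibitem[DHL]{DHL} D. E. Dutkay, J. Haussermann and C.-K. Lai, \emph{Hadamard
triples generate self-affine spectral measures}, Trans. Amer. Math. Soc.
\textbf{371} (2019), 1439--1481.

\bibitem[DJ]{DJ} D. E. Dutkay and P. E. T. Jorgensen, \emph{Probability and
Fourier duality for affine iterated function systems}, Acta Appl. Math.
\textbf{107} (2009), 293--311.

\bibitem[DL]{DL} D. E. Dutkay and C.-K. Lai, \emph{Uniformity of measures with
Fourier frames}, Adv. Math. \textbf{252} (2014), 684--707.

\bibitem[Hu]{Hu} J. E. Hutchinson, \emph{Fractals and self-similarity},
Indiana Univ. Math. J. \textbf{30} (1981), 713--747.

\bibitem[JP1]{JP1} P. E. T. Jorgensen and S. Pedersen, \emph{Harmonic analysis
of fractal measures}, Constr. Approx. \textbf{12} (1996), 1--30.

\bibitem[JP2]{JP2} P. E. T. Jorgensen and S. Pedersen, \emph{Dense analytic
subspaces in fractal $L^2$-spaces}, J. Anal. Math. \textbf{75} (1998),
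185--228.

\bibitem[La]{La} I. \L aba, \emph{The spectral set conjecture and
multiplicative properties of roots of polynomials}, J. London Math. Soc.
\textbf{65} (2002), 661--671.

\bibitem[LW]{LW} I. \L aba and Y. Wang, \emph{On spectral Cantor measures},
J. Funct. Anal. \textbf{193} (2002), 409--420.

\bibitem[Le]{Le} C. Lech, \emph{A note on recurring series}, Ark. Mat.
\textbf{2} (1953), 417--421.

\bibitem[Lu]{Lu} Z.-Y. Lu, \emph{Integer reciprocal contraction ratios of
self-similar spectral measures}, arXiv:2611.38773.

\bibitem[PLT]{PLT} J. de Dios Pont, L. Liehr and M. A. Taylor, \emph{Cantor
measures with odd base do not admit Fourier frames}, arXiv:2607.08656.

\bibitem[Sz]{Sz} S. Szab\'o, \emph{A type of factorization of finite abelian
groups}, Discrete Math. \textbf{54} (1985), 121--124.

\end{thebibliography}

\end{document}
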